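\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[textwidth=14.5cm, textheight=22cm]{geometry}
\usepackage{hyperref}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\mcal}{\mathcal{M}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ttt}{\mathfrak{t}}
\DeclareMathOperator{\h}{H}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\ic}{IC}
\DeclareMathOperator{\SP}{SP}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hilb}{Hilb}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
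\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\title{Rational Homology of Instanton Moduli Spaces\\ for All Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine the rational homology of the moduli space of based
$G$-instantons on $S^4$, in every charge and every degree, for every simple group $G$.
This includes the orthogonal, symplectic and exceptional groups.
The answer is the cohomology of an explicit finite complex, made by replacing
characteristic classes with power series. When $G$ is not simply laced, the series
are twisted by a diagram automorphism. The same complex describes the equivariant
homology as a torsion $\h^*(\B G)$--module.
\end{abstract}

\section{Introduction}
Let $M_k$ be the moduli space of based $G$-instantons of charge $k$ on $S^4$.
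The study of its homology was begun by Atiyah and Jones \cite{AJ78}.
As $k$ grows, $M_k$ approximates a component of $\Omega^3 G$.
Taubes \cite{Tau89} proved this in the limit, and explicit stable ranges were found by
Boyer, Hurtubise, Mann and Milgram \cite{BHMM93} for $SU(2)$ and by
Kirwan \cite{Kir94} and Tian \cite{Tia96} for other classical groups.
That leaves the problem of finding the homology above the stable range,
which is already singled out at the end of \cite{BHMM92}.

The known results on this problem are partial. They cover charge one \cite{Jut08},
charge two for $SU(2)$ \cite{Hat87}, limits of infinite rank \cite{NS96}, and
families of classes made by homology operations \cite{BM88, BMW91}.
Braverman, Finkelberg and Gaitsgory \cite{BFG06} computed the intersection cohomology
of the Uhlenbeck partial compactification of $M_k$. This leads to
point counts \cite{BFK12}, which only see alternating sums of Betti numbers.

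In this paper we solve the problem rationally, for all $G$ and all $k$.
We write down a free differential graded algebra, depending only on the invariant
polynomials of a reflection group, whose part of charge $k$ is a finite complex
computing $\h_*(M_k)$. We do not give a closed formula for the ranks of its differentials.
The method has a parallel in Barnes's rational orthogonal calculus \cite{Bar17},
where a polynomial functor is analysed rationally through torsion modules over a ring of
characteristic classes. We exhibit $M_k$ as the initial value of a polynomial functor
and identify all the other values as modules over $\h^*(\B G)$.

The main difficulty is that outside type $A$ the Uhlenbeck space has no
resolution by torsion-free sheaves, and for the exceptional groups no ADHM description is available.
The module structure gets us past this. Our modules turn out to be free, so they are determined by
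their localisations at the roots of $G$, and these only involve $SU(2)$.
The principle goes back to Chang and Skjelbred \cite{CS74}.
Its implementation by hyperbolic restriction follows Braverman, Finkelberg and
Nakajima \cite{BFN16}, who used it to construct $\mathcal W$-algebra actions on
intersection cohomology for simply laced $G$.
Our functor is related to the bar constructions of Santos \cite{San20}.

\paragraph{Organisation}
Section \ref{sec:recap} collects the results that we quote about Uhlenbeck spaces.
Section \ref{sec:main} defines the complex and states the main result,
Theorem \ref{thm:main}, with examples.

The remaining sections contain the proof.
Section \ref{sec:poly} constructs the polynomial functor and
Section \ref{sec:alg} constructs its algebraic counterpart.
We show that the two agree for $SU(2)$ in Section \ref{sec:rankone}
and for all groups in Section \ref{sec:general}.

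\section{Instanton moduli spaces}\label{sec:recap}
From now on $G$ is an almost simple, simply connected complex group,
with dual Coxeter number $h$, maximal torus $T$ and Weyl group $W$.
We use complex coefficients, which has no effect on Betti numbers.
Let $R=\h^*(\B T)=\cc[\ttt]$ and let $\delta \in R$ be the product of the roots.
Tensor powers of $R$-algebras are taken over $R$.

\subsection{Folded root systems}\label{sec:fold}
We attach to $G$ a simply laced root system $X$ with a diagram automorphism $\tau$ of order $r$.
Let $\hh$ be its reflection representation and put $\zeta=e^{2\pi i/r}$.
Choose homogeneous generators $f_i$ for the invariant polynomials on $\hh$,
of degrees $d_i$, with $f_i \circ \tau=\zeta^{\epsilon_i} f_i$.
If $G$ is simply laced then $X$ is its own root system, $r=1$ and all roots count as long.
Otherwise the data are as follows.
\[
\begin{array}{c|cccc}
G & B_n & C_n & F_4 & G_2 \\ \hline
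X & A_{2n-1} & D_{n+1} & E_6 & D_4 \\
r & 2 & 2 & 2 & 3 \\
d_i \text{ with } \epsilon_i \neq 0 & 3,5,\dots,2n-1 & n+1 & 5,9 & 4,4
\end{array}
\]
Thus $X^{(r)}$ is the Langlands dual of the affine root system of $G$.
All congruences below are modulo $r$.

Let $\hh_m$ be the $\zeta^m$-eigenspace of $\tau$. We use the following standard facts.
The group $W$ is the centraliser of $\tau$ in the Weyl group of $X$, and we may identify
$\ttt$ with $\hh_0$. For $m \not\equiv 0$, the short reflections act trivially on $\hh_m$,
which is the reflection representation of the symmetric group generated by the long simple reflections.
The roots of $X$ that vanish on the wall of a root $\beta$ of $G$ form, up to sign,
one $\tau$-orbit of mutually orthogonal roots, and $s_\beta$ is the product of their reflections.
We choose a member $\tilde\beta$ of this orbit. The orbit has $r/\iota(\beta)$ elements, where
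$\iota(\beta)$ is $1$ for a long root and $r$ for a short root.
The number $\iota(\beta)$ is also the Dynkin index of the corresponding $SL_2 \subset G$.

\subsection{Uhlenbeck spaces}
Following \cite{Don84, BFG06}, we regard $M_k=M_k(G)$ as the moduli space of
$G$-bundles on $\pp^2$ with second Chern class $k$ and a trivialisation on the line at infinity.
It is a smooth symplectic variety of dimension $2kh$.
We write $x,y$ for the coordinates on $\cc^2$ and $\SP^n$ for the symmetric product.
Intersection complexes are normalised to be perverse.

\begin{theorem}[\cite{BFG06}]\label{thm:bfg}
There are affine varieties $U_k$, containing $M_k$ as a dense open subset, with commuting
actions of $G$ and the affine group of $\cc^2$, such that the following hold.
\begin{enumerate}
\item $U_k=\coprod_n M_{k-n} \times \SP^n \cc^2$. The points of $\cc^2$ that occur are
called \textbf{ideal points}. Adding ideal points defines finite maps
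$U_{k-n} \times \SP^n\cc^2 \to U_k$. A subgroup $SL_2$ of index $\iota$ gives finite maps
$U_j(SL_2) \to U_{\iota j}(G)$, which multiply the ideal points by $\iota$.
Dilations contract $U_k$ to the point $k \cdot 0$.
\item Each non-zero linear form $\ell$ on $\cc^2$ gives a \textbf{spectrum}
$\spec_\ell \colon U_k \to \SP^k\cc$, the sum of the divisor of jumping lines and the images of the ideal points.
There are \'etale \textbf{factorisation} maps to $U_{k+l}$ from the set of pairs in
$U_k \times U_l$ with disjoint spectra. They are associative, commutative and natural in $G$,
and they add spectra and ideal points. For disjoint open sets $\Omega_1,\Omega_2 \subset \cc$
they identify the locus with spectrum in $\Omega_1 \cup \Omega_2$ with the product of the loci
with spectrum in $\Omega_1$ and in $\Omega_2$, all charges being taken together.
\item The cohomology sheaves of $\ic(U_k)$ are locally constant on the \textbf{strata},
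which are defined by fixing the multiplicities of the ideal points.
The space $\bigoplus_k \h^*_c(U_k,\ic)$ has the Poincar\'e series of a polynomial algebra with one
generator of charge $m$ and degree $2d_i$ for each $i$ and each $m \geqslant 1$ with $m \equiv \epsilon_i$.
\end{enumerate}
\end{theorem}

The last statement is \cite[Theorem 7.10]{BFG06}. There it is phrased in terms of the
centraliser of a principal nilpotent in the dual affine Lie algebra.
Kostant's description of that centraliser gives the form above.

We often use the \textbf{contraction principle}: if $Y \subset U_k$ contains $k \cdot p$ and is
preserved by dilations about $p$ with ratio in $(0,1]$, then $\h^*(Y,\ic)$ is the stalk of $\ic$ at $k\cdot p$.
This is standard for open $Y$, and any such $Y$ has a cofinal system of open neighbourhoods of the same kind.
Since $U_k$ is a cone, this stalk is pure.

Define
\[
A=\bigoplus_k \h^*_{T,c}(U_k,\ic).
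\]
By Theorem \ref{thm:bfg}(3), $A$ is a free $R$-module with a $W$-invariant basis, and its part of positive charge
lies in degrees at least $4$. By contraction and duality, $A$ is unchanged if we confine the spectrum to a disc.
Hence factorisation makes $A$ a commutative $R$-algebra.
The product does not depend on $\ell$, as $GL_2$ is connected.
A class of charge $k$ and degree $j$ is said to have \textbf{weight} $2kh-j$.

\subsection{Localisation}\label{sec:loc}
Let $\lambda$ be a cocharacter of $T$. A framed bundle is fixed by $\lambda$ exactly when it
reduces to the centraliser of $\lambda$, and then it reduces to the derived subgroup of that centraliser.
So the fixed locus $U_k^\lambda$ is $\SP^k \cc^2$ for regular $\lambda$.
If $\lambda$ lies on the wall of $\beta$ and on no other wall, then
\begin{equation}\label{eq:fixed}
U_k^\lambda=\coprod_j M_j(SL_2) \times \SP^{k-\iota j}\cc^2, \qquad \iota=\iota(\beta).
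\end{equation}
Let $U^+$ be the attracting set of $\lambda$ and $p \colon U^+ \to U^\lambda$ the limit map.
The \textbf{hyperbolic restriction} of an equivariant complex $K$ is $\Phi_\lambda K=p_!(K|U^+)$.
By Braden's theorem \cite{Bra03}, $\Phi_\lambda \ic$ is a sum of shifted simple perverse sheaves and is
Verdier dual to $\Phi_{-\lambda}\ic$. Hyperbolic restriction commutes with finite direct images,
exterior products and \'etale maps. For regular $\lambda$ it depends only on the chamber,
and by base change it may be carried out in two steps, starting with a cocharacter in a facet of that chamber,
see \cite[Chapter 4]{BFN16}.

For every $T$-invariant open set $O \subset U_k$ there are natural maps
\begin{equation}\label{eq:loc}
\h^*_{T,c}(O,\ic) \longrightarrow \h^*_{T,c}(O^\lambda,\ic) \longleftarrow \h^*_{T,c}(O^\lambda,\Phi_\lambda\ic).
\end{equation}
The Lie algebra of each stabiliser in $T$ is an intersection of walls.
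So by the localisation theorem both maps become isomorphisms once we invert the roots that do not vanish on $\lambda$.
In particular each regular $\lambda$ defines a free $R$-submodule
\[
\hcal_\lambda=\bigoplus_k \h^*_{T,c}(\SP^k\cc^2,\Phi_\lambda \ic) \ \subset \ A[\delta^{-1}].
\]

\section{The rational homology theorem}\label{sec:main}

\subsection{Motivation}
A polynomial functor in the sense of Weiss \cite{Wei95} can be recovered at a vector space
from its values at larger ones. Barnes \cite{Bar17} shows that rationally its layers are
algebraic: by Greenlees and Shipley \cite{GS14} they are torsion modules on which
the Pontryagin and Euler classes act by cap product.

Our argument has a similar shape, with finite sets in place of vector spaces, although no theorem of \cite{Bar17} is needed.
For a finite set $S \subset \cc$, let $U_k(S)$ be the part of $U_k$ where ideal points are permitted only on the lines
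$y=s$ with $s \in S$. Then $U_k(\emptyset)=M_k$. There are at most $k$ ideal points, so the
cohomology of $U_k(S)$ is a polynomial functor of $S$ of degree $k$.
Its value at $\emptyset$ is therefore determined by its other values.
These are far simpler than $M_k$, and the action of the characteristic classes is enough to find them.

\subsection{The algebraic model}
A \textbf{twisted arc} is a series $\varphi(z)=\sum_{m \geqslant 0}\varphi_m z^m$ with $\varphi_m \in \hh_m$.
Let $\hcal$ be the ring of polynomial functions of the $\varphi_m$.
A linear function of $\varphi_m$ has charge $m$ and degree $2$, hence weight $2(mh-1)$.
The functions of $\varphi_0$ form the subring $R$.
Put $F=\hcal[\delta^{-1}]$ and let $\Omega_F$ be the de Rham complex of $F$ over $R[\delta^{-1}]$.
Write $\theta=z\,\partial/\partial z$. We define series of functions $a_i(z)=\sum_{m \geqslant 0} a_{i,m}z^m$ and of
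one-forms $b_i(z)=\sum_{m \geqslant 1} b_{i,m}z^m$ by
\begin{equation}\label{eq:ab}
a_i=f_i(\varphi), \qquad d\varphi=\theta\Big(\sum_i b_i \nabla f_i(\varphi)\Big).
\end{equation}
The gradients $\nabla f_i(\varphi_0)$ with $\epsilon_i \equiv -m$ form a basis of $\hh_m$ when $\delta(\varphi_0) \neq 0$.
So the $b_i$ are well defined. The non-zero coefficients are as follows.
\[
\begin{array}{c|ccc}
 & \text{range} & \text{charge} & \text{weight} \\ \hline
a_{i,m} & m \geqslant 0, \ m \equiv \epsilon_i & m & 2(mh-d_i) \\
b_{i,m} & m \geqslant 1, \ m \equiv -\epsilon_i & m & 2(mh+d_i-2)
\end{array}
\]
The $a_{i,0}$ are polynomial generators of $R^W=\h^*(\B G)$. The other $a_{i,m}$ are polynomial generators
of $F$ over $R[\delta^{-1}]$, and the $b_{i,m}$ are a basis of $\Omega^1_F$.

\begin{definition}
The \textbf{instanton complex} $\ccal$ is the subalgebra $\cc[a_{i,m}] \otimes \bigwedge[b_{i,m}]$ of $\Omega_F$.
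We let $\overline{\ccal}$ be its quotient by the $a_{i,0}$.
\end{definition}

To see that $\ccal$ is a complex, let $D_i$ be the Hessian of $f_i$, viewed as an endomorphism of $\hh$.
By Solomon's theorem \cite{Sol63}, the invariant differential forms on $\hh$ are generated by the $f_i$ and $df_i$.
The commutator $[D_i,D_j]$ is skew, so it is an invariant two-form.
Hence there are polynomials $g_{ij}$, $c_{ij}^l$ and $c_{ij}^{lp}$ in the basic invariants with
\begin{gather*}
\langle \nabla f_i,\nabla f_j\rangle=g_{ij}, \qquad
D_i \nabla f_j=\sum_l c_{ij}^l \nabla f_l, \\
[D_i,D_j]\,v=\sum_{l,p} c_{ij}^{lp}\,\langle \nabla f_p,v\rangle \nabla f_l .
\end{gather*}

\begin{lemma}\label{lem:diff}
The algebra $\ccal$ is closed under $d$, and
\begin{align*}
da_j &= \sum_i g_{ij}(a)\,\theta b_i+\sum_{i,l} c_{ij}^l(a)\, b_i\, \theta a_l, \\
db_l &= \sum_{i,j} c_{ij}^l(a)\, b_i\, \theta b_j+\sum_{i<j}\sum_p c_{ij}^{lp}(a)\, b_i b_j\, \theta a_p .
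\end{align*}
\end{lemma}
\begin{proof}
We have $d\varphi=\sum_j (\theta b_j \nabla f_j+b_j D_j\theta\varphi)$. Pairing this with a gradient gives the first formula.
Since $\theta$ is injective on series without constant term, $\sum_i b_i\nabla f_i$ is closed.
Thus $\sum_l db_l \nabla f_l=\sum_i b_i D_i\,d\varphi$, and substituting for $d\varphi$ gives the second.
\end{proof}

The operator in the first formula is the Poisson operator of hydrodynamic type that Dubrovin \cite{Dub98}
associates with the orbit space of a reflection group.

\subsection{The main theorem}
The differential preserves charge and weight. We write $\h^q(-)_{k,w}$ for cohomology
in form degree $q$, charge $k$ and weight $w$.

\begin{theorem}\label{thm:main}
For every $G$, $k$ and $n$ there is an isomorphism
\[
\h_n(M_k(G);\qq) \otimes \cc \ \cong \bigoplus_{w-q=n} \h^q(\overline{\ccal})_{k,w}.
\]
The summand of weight $w$ is dual to the part $\gr_w \h^n(M_k)$ of the weight filtration.
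Likewise, the associated graded of the homology of the homotopy orbits $(M_k)_{hG}$ is the
cohomology, in charge $k$, of the complex of torsion $\h^*(\B G)$--modules
\[
\ccal \otimes_{\h^*(\B G)} \h_*(\B G).
\]
\end{theorem}
\begin{proof}
By Theorem \ref{thm:compare}, $A$ is a polynomial algebra and the functors $\Gamma$ of
Definition \ref{def:gamma} and $\Lambda$ of Definition \ref{def:lambda} are isomorphic.
Proposition \ref{prop:weights} expresses both homologies in terms of the \v{C}ech complex of $\Gamma$.
Proposition \ref{prop:vanest} compares the \v{C}ech complex of $\Lambda$ with $R \otimes_{R^W} \ccal$.
That comparison is by $W$-equivariant quasi-isomorphisms of bounded complexes of free $R$-modules,
so it survives taking invariants and tensoring with a module.
\end{proof}

We illustrate the theorem with some calculations.

\begin{ex}
In charge one the differential of $\overline{\ccal}$ vanishes. So $M_1$ has Poincar\'e polynomial
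$\sum_{\epsilon_i \equiv 1}(t^{2(h-d_i)}+t^{2(h+d_i)-5})$.
This recovers the rational cohomology of the minimal nilpotent orbit \cite{Jut08}.
\end{ex}

\begin{ex}
For $SU(2)$ we have $da=2a\,\theta b+b\,\theta a$ and $db=b\,\theta b$.
This is the cochain complex of the Lie algebra $L_1$ of vector fields $z^{m+1}\partial_z$ with $m \geqslant 1$,
with coefficients in functions on quadratic differentials.
For $k=1,\dots,5$ the Poincar\'e polynomials are
\[
1+t^3, \quad 1+t^7, \quad 1+t^7, \quad 1+t^{11}, \quad 1+t^{11}+t^{15}+t^{18}.
\]
The monomials with no factor $a_m$ span a summand that computes $\h^*(L_1)$.
So Goncharova's theorem \cite{Gon73} gives a non-zero class in $\h_{4k-q}(M_k)$ whenever $k=(3q^2 \pm q)/2$.
\end{ex}

\begin{ex}
For the compact symplectic group $Sp(n)$, the $f_i$ are the Pontryagin classes and the Euler class $e$ of
$SO(2n+2)$, and $\tau$ generates $O(2n+2)/SO(2n+2)$. The Pontryagin series are even in $z$ and the Euler series is odd.
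In charge two the only differential sends $a_{p_1,2}$ to a non-zero multiple of $a_{e,1}b_{e,1}$.
So $M_2$ has Poincar\'e polynomial
\[
(1+t^{4n+3})(1+t^4+\dots+t^{4n-4}).
\]
For $G_2$ there is no differential in charge two, and we obtain $1+t^8+t^{11}+t^{19}$.
\end{ex}

\begin{corollary}
Let $c$ be $2$ in types $A$ and $C$, $4$ in types $B_n$ ($n \geqslant 3$), $D_n$ ($n \geqslant 4$) and $G_2$,
$6$ in types $E_6$ and $F_4$, $8$ in type $E_7$ and $12$ in type $E_8$.
Then $M_k$ and $M_{k+1}$ have the same Betti numbers in degrees up to $c(k+1)-2$.
\end{corollary}
\begin{proof}
The algebra $\overline{\ccal}$ has one generator $\sigma$ of weight zero, and it is a cocycle of charge one.
By the list of degrees $d_i$, every other generator of charge $m$ has $w-q \geqslant cm$.
So multiplication by $\sigma$ is an injective chain map whose cokernel in charge $k+1$ has $w-q \geqslant c(k+1)$.
\end{proof}

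\section{The polynomial functor}\label{sec:poly}

\subsection{Permitted ideal points}
For any $D \subset \cc$, let $U_k(D) \subset U_k$ be the locus where every ideal point has its $y$-coordinate in $D$.
Its complement is the image of $U_{k-1} \times \cc \times (\cc \setminus D)$ under a finite map.
So it is open when $D$ is open and constructible when $D$ is finite.
In what follows $S$ is a finite set of integers and $D_S$ is the union of the open discs of radius $1/4$ about its points.

\begin{definition}\label{def:gamma}
For non-empty $S$, let $\Gamma_S=\bigoplus_k \h^*_{T,c}(U_k(D_S),\ic)$.
Extension by zero makes this a functor of $S$ with respect to inclusions.
\end{definition}

The open inclusions $\{\spec_y \subset D_S\} \subset U_k(D_S) \subset U_k$ induce maps
\begin{equation}\label{eq:generic}
A^{\otimes S} \longrightarrow \Gamma_S \overset{\mu}{\longrightarrow} A
\end{equation}
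whose composite is multiplication. The smallest of these sets contains every $T$-fixed point of $U_k(D_S)$.
Hence the first map is an isomorphism after inverting $\delta$.

\begin{lemma}\label{lem:thin}
Restriction $\h^*(U_k(D_S),\ic) \to \h^*(U_k(S),\ic)$ is an isomorphism.
\end{lemma}
\begin{proof}
Consider finite sets $C \subset \mathbb{R}$ that miss the closure of $D_S$ and separate the points of $S$.
Let $O_C$ be the open set where no point of $\spec_y$ has real part in $C$.
These sets cover $U_k$ and are closed under finite intersection. By Mayer--Vietoris it is enough to
prove the claim after intersecting with one of them.

Factorisation writes the two intersections as disjoint unions of products,
with one factor for each vertical strip cut out by $C$.
A strip that misses $S$ contributes the same factor to both.
For a strip containing $s \in S$, the contraction principle about $(0,s)$ applies to both factors,
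with the other factors as parameters.
\end{proof}

\subsection{Freeness}

\begin{proposition}\label{prop:free}
Suppose that $A$ is a polynomial algebra over $R$ on homogeneous generators. Then $\Gamma_S$ is a free $R$-module.
It has the Poincar\'e series of a polynomial algebra over $A$, with $|S|-1$ generators of charge $m$ and degree $4-2d$
for each generator of $A$ of charge $m$ and degree $2d$.
\end{proposition}
\begin{proof}
It suffices to show that the non-equivariant groups are even and have the corresponding series.
Let $\bar A=A \otimes_R \cc$. Split $D_S$ into one disc $D_0$ and the remainder $D'$.
Filtering $U_k(D_S)$ by the number $n$ of ideal points over $D'$ gives locally closed pieces
\[
Z_n=U_{k-n}(D_0) \times \SP^n(\cc \times D').
\]
Choose disjoint discs $\Omega_1$ and $\Omega_2$. Let $Z_n^\circ \subset Z_n$ be the open set where the
$x$-spectra of the two factors lie in $\Omega_1$ and $\Omega_2$ respectively.
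Each stratum of $Z_n$ is the product of some $M_j$ with two configuration spaces.
Rescaling $x$ shows that the inclusion of its intersection with $Z_n^\circ$ is a homotopy equivalence.
As $\ic$ has locally constant cohomology on the strata, Poincar\'e duality gives
$\h^*_c(Z_n,\ic) \cong \h^*_c(Z_n^\circ,\ic)$. By factorisation and contraction this is
\[
\bar A_{k-n} \otimes \h^*_c(\SP^n(\Omega_2 \times D'),\ic(U_n)).
\]

Let $\mathcal A$ be the total cohomology sheaf of $\ic(U_n)$ on $\SP^n\cc^2$.
Given a point $\sum n_i p_i$, choose a linear form that separates the $p_i$.
Factorisation identifies the stalk of $\mathcal A$ with the dual of $\bigotimes_i \bar A_{n_i}$.
The set of such forms is connected, so the choice does not matter.
The maps from one stalk to the stalks at nearby points are dual to multiplication, by the definition of the product.

For a monomial of charge $n$ in the generators of $\bar A$, with exponents $n_\alpha$, consider the finite map
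$\prod_\alpha \SP^{n_\alpha}\cc^2 \to \SP^n\cc^2$ which weights each point by the charge of its generator.
Take the direct image of the constant sheaf, and sum over all monomials.
The stalk of this sum at $\sum n_i p_i$ consists of the functions on tuples of monomials of charges $n_i$,
and the maps between stalks are again dual to multiplication. So the sum is isomorphic to $\mathcal A$.

Finally, $\h^*_c(\SP^j(\Omega_2 \times D'))$ is the $j$th symmetric power of a space of dimension $|S|-1$ in degree $4$.
Everything is therefore even, all the spectral sequences collapse, and the series is as stated.
\end{proof}

\subsection{Recovering the moduli space}
Fix $k \geqslant 1$ and a set $S$ with $k+1$ elements. For a functor $\Gamma$ on its non-empty subsets,
let $\check C(\Gamma)$ be the charge $k$ part of the complex with $\bigoplus_{|S'|=q+1}\Gamma_{S'}$ in degree $q$
and the usual alternating differential.

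\begin{proposition}\label{prop:weights}
Under the hypothesis of Proposition \ref{prop:free}, $\gr_w \h^{w-q}(M_k)$ is dual to the weight $w$ part of
$\h^q(\check C(\Gamma) \otimes_R \cc)$. The same holds for $\h^*_G(M_k)$ and
$\check C(\Gamma)^W \otimes_{\h^*(\B G)} \h_*(\B G)$, compatibly with the action of $\h^*(\B G)$.
\end{proposition}
\begin{proof}
We first put a mixed Hodge structure on the cohomology of the constructible set $Y=U_k(S)$.
Partition $U_k$ into invariant subvarieties, ordered so that initial unions are open, such that $Y$ is a union of pieces.
In the derived category of mixed Hodge modules \cite{Sai90}, glue the degenerate $t$-structures with
$D^{\leqslant 0}=0$ on the pieces in $Y$ and $D^{\geqslant 0}=0$ on the other pieces \cite[Th\'eor\`eme 1.4.10]{BBD82}.
Truncation gives a map $\ic[-2kh] \to K$ which is an isomorphism on the stalks at points of $Y$, and such that
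the $!$-restriction of $K$ to each of the other pieces is zero.

Let $i \colon Y \to U_k$ be the inclusion. The cone of the map of underlying complexes $K \to Ri_*i^*K$
has zero $*$-restriction or zero $!$-restriction on every piece. By induction on the pieces it is zero.
Hence $\h^*(O,K)=\h^*(O \cap Y,\ic[-2kh])$ for every open set $O$.

For $s \in S$, let $O_s$ be the Zariski open set where no ideal point lies on $y=s$.
These sets cover $U_k$, because $|S|>k$. For $I \subset S$, the intersection of $Y$ with the $O_s$ for $s \in I$ is $U_k(S \setminus I)$.
The \v{C}ech spectral sequence of $K$ is therefore
\[
E_1^{p,w}=\bigoplus_{|S'|=k-p}\h^w(U_k(S'),\ic[-2kh]) \ \Longrightarrow \ \h^{p+w}(U_k(S),\ic[-2kh]),
\]
with $0 \leqslant p \leqslant k$. It is a spectral sequence of mixed Hodge structures, since the \v{C}ech resolution of the
constant sheaf is exact in the constructible $t$-structure on mixed Hodge modules.
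The column $p=k$ is $\h^*(M_k)$.
Finite dimensional approximations to the Borel construction give the same statements for $T$ and for $G$.

Let $S'$ be non-empty. By Lemma \ref{lem:thin} and duality, the $T$-equivariant cohomology of $U_k(S')$ is the
$R$-dual of the free module $\Gamma_{S'}$ in charge $k$. So the dual of the first map in (\ref{eq:generic}) is injective.
By contraction, this dual is restriction to the stalks at the points $\sum_{s \in S'} n_s \cdot (0,s)$.
These stalks are pure, by factorisation. Hence the $T$-equivariant cohomology is pure.
So are the ordinary cohomology, which is a quotient of it, and the $G$-equivariant cohomology, which is a subspace.

Now apply $\gr_w$. The columns $p<k$ are concentrated in row $w$, and the abutment is concentrated in total degree $w$.
Augment row $w$ of these columns by the abutment. The result is the dual of the weight $w$ part of the \v{C}ech complex,
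with column $p$ in \v{C}ech degree $q=k-p-1$. The only other differentials run from position $(p,w)$ to position $(k,w-q)$.
Nothing survives outside the column $p=0$, as the abutment injects into that column:
each point $\sum n_s \cdot (0,s)$ lies in some $O_s$.
This holds equivariantly. Non-equivariantly, the only further possible survivors lie at $(k,w-k)$,
and there are none. Indeed the equivariant case shows that the \v{C}ech complex has
cokernel in degree $k$ dual to that group, while Proposition \ref{prop:free}, applied with each choice of $D_0$,
gives a basis of $\Gamma_S$ in charge $k$ whose members each involve at most $k$ of the discs, so this cokernel is zero.
Hence the remaining differentials give the stated isomorphisms.
\end{proof}

\section{The algebraic functor}\label{sec:alg}

\subsection{Taylor expansions}
Let $\ocal=R[a_{i,m} : m \geqslant 1] \subset F$.
For each index $\kappa=(i,m)$ of a generator $b_\kappa$, let $e_\kappa$ be the $R$-linear derivation of $F$ with
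\[
e_\kappa \varphi=\theta(z^m \nabla f_i(\varphi)).
\]
Then $d=\sum b_\kappa e_\kappa$ on $F$. The derivation $e_\kappa$ lowers charge by $m$,
so infinite linear combinations of the $e_\kappa$ make sense.
Lemma \ref{lem:diff} says that the $e_\kappa$ preserve $\ocal$ and that their brackets are $\ocal$-linear combinations of the $e_\kappa$.
Write $e_{\kappa,s}$ for $e_\kappa$ acting on the factor $s$ of $F^{\otimes S}$,
and $\mu \colon F^{\otimes S} \to F$ for multiplication.

\begin{definition}\label{def:lambda}
For non-empty $S$, let $\Lambda_S$ be the set of $\gamma \in F^{\otimes S}$ such that
$\mu(u\gamma) \in \ocal$ for every (possibly empty) product $u$ of operators $e_{\kappa,s}$.
\end{definition}

This is a subring containing $\ocal^{\otimes S}$. It is stable under $W$ and under the $e_{\kappa,s}$.

\begin{lemma}\label{lem:taylor}
Fix $s_0 \in S$ and an ordering of the indices $\kappa$. The formula
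\[
\gamma \longmapsto \mu\Big(\prod_{s \neq s_0}\prod_\kappa \exp(t_{\kappa,s}e_{\kappa,s})\,\gamma\Big)
\]
defines a ring isomorphism $\Lambda_S \cong \ocal[t_{\kappa,s} : s \neq s_0]$,
natural for inclusions of sets containing $s_0$.
\end{lemma}
\begin{proof}
The formula defines a ring map $F^{\otimes S} \to F[t_{\kappa,s}]$ which is the identity on the factor $s_0$.
It sends the copy of $\varphi_m$ in the factor $s$ to $m\sum_i t_{(i,m),s}\nabla f_i(\varphi_0)$ plus a polynomial over $F$ in
variables $t$ of smaller charge. So it is an isomorphism.

It clearly sends $\Lambda_S$ into $\ocal[t]$. Conversely, suppose the image of $\gamma$ lies in $\ocal[t]$.
A product of operators $e_{\kappa,s}$ with $s \neq s_0$ can be rewritten as a combination of ordered products, with coefficients
in $\ocal^{\otimes S}$ on the left. So $\mu(u\gamma) \in \ocal$ for such products $u$.
Operators in different factors commute, and those in the factor $s_0$ can be removed one at a time using
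$\mu \circ \sum_s e_{\kappa,s}=e_\kappa \circ \mu$. Thus $\gamma \in \Lambda_S$.
\end{proof}

The next proof is a form of van Est's comparison of group and Lie algebra cohomology.

\begin{proposition}\label{prop:vanest}
The complex $\check C(\Lambda)$ and the charge $k$ part of $R \otimes_{R^W}\ccal$ map
by $W$-equivariant quasi-isomorphisms to a common bounded complex of free $R$-modules.
\end{proposition}
\begin{proof}
Adjoin a point $*$ to $S$. For $S' \subset S$ put $K(S')=\Lambda_{S' \cup *} \otimes \bigwedge[b_\kappa]$,
with the de Rham differential in the factor $*$. Then $K(\emptyset)=R \otimes_{R^W}\ccal$.

Take $s_0=*$ in Lemma \ref{lem:taylor}. Ignoring $d$, the cube $K$ splits according to which elements of $S$ occur in a monomial in the $t_{\kappa,s}$.
In charge $k$ some element of $S$ does not occur. So the total complex of the cube is acyclic, and
$K(\emptyset) \to \check C(K)$ is a quasi-isomorphism in charge $k$.

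Now let $S'$ be non-empty and take $s_0 \in S'$. Then $\Lambda_{S' \cup *}=\Lambda_{S'}[t_{\kappa,*}]$ and $d$ is linear over $\Lambda_{S'}$.
The matrix $(e_{\kappa,*}t_{\kappa',*})$ becomes the identity when the $t$ are set to zero.
By considering charges, we see that it is unitriangular. So the $dt_{\kappa,*}$ may replace the $b_\kappa$ as exterior generators.
By the Poincar\'e lemma, $\Lambda_{S'} \to K(S')$ is a quasi-isomorphism. Hence so is $\check C(\Lambda) \to \check C(K)$.
\end{proof}

\subsection{Localisation at a root}
Let $\Lambda^1_S$ be the ring $\Lambda_S$ for the group $SL_2$, where $\varphi$ is a scalar series.
If $\psi$ is a scalar series in $z^\iota$, we write $\Lambda_S^1(\psi)$ for the ring obtained by substituting its coefficients for those of $\varphi$.
Since $\Lambda^1_S$ is bigraded,
\begin{equation}\label{eq:rescale}
\Lambda_S^1(c_0\psi(cz))=\Lambda_S^1(\psi(z)) \qquad \text{for all } c_0,c \in \cc^\times .
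\end{equation}
For a root $\beta$ of $G$, put $\varphi_\beta(z)=\tilde\beta(\varphi(z))$. This is a series in $z^{\iota(\beta)}$.
Its coefficients are a basis for the linear functions in $\hcal$ on which $s_\beta$ acts by $-1$.
Let $\Psi_\beta$ be the space of $s_\beta$-invariant linear functions of positive charge.
A subscript $(\beta)$ denotes localisation at that prime ideal of $R$.

\begin{lemma}\label{lem:local}
The ring $(\Lambda_S)_{(\beta)}$ is generated over $R_{(\beta)}$ by $\Lambda_S^1(\varphi_\beta)$ and the $|S|$ copies of $\Psi_\beta$.
\end{lemma}
\begin{proof}
Let $W'$ be generated by the reflections in the orbit of $\tilde\beta$. It is the stabiliser, in the Weyl group of $X$,
of a generic point of the wall. So the $f_i$ are \'etale coordinates on $\hh/W'$ at that point.
Another set of coordinates consists of the squares of the roots in the orbit together with the $W'$-invariant linear forms.
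The change of coordinates commutes with $\tau$. Hence $\ocal_{(\beta)}$ is generated over $R_{(\beta)}$ by $\Psi_\beta$ and the coefficients of $\varphi_\beta^2$.

The gradients of the two sets of coordinates, evaluated at $\varphi$, differ by an invertible matrix over $\ocal_{(\beta)}[[z]]$.
So the $\ocal_{(\beta)}$-linear combinations of the $e_\kappa$ have a second basis.
It consists of the partial derivatives in the variables $\Psi_\beta$ and the derivations
$\varphi_\beta \mapsto \theta(z^{\iota(\beta) j}\varphi_\beta)$, $j \geqslant 1$, that kill $\Psi_\beta$.
The localised form of Definition \ref{def:lambda} is independent of the basis, and Lemma \ref{lem:taylor} holds for either.
For the second basis, the map of that lemma is the tensor product of the map for $SL_2$ with a linear change of the variables $\Psi_\beta$.
\end{proof}

\section{The group of rank one}\label{sec:rankone}

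\subsection{Splitting off ideal points}
Let $Y_k$ be the right hand side of (\ref{eq:fixed}). The case $\iota=1$ is $U_k(SL_2)$.
We call the stratum $\{k \cdot p\} \cong \cc^2$ the \textbf{diagonal}.

\begin{lemma}\label{lem:split}
Let $K_k$ be equivariant semisimple perverse sheaves on $Y_k$, smooth along the strata, with associative and commutative
factorisation isomorphisms. Suppose that $K_{\iota j}$ restricts to $\cc[4j]$ on $M_j(SL_2)$, compatibly with factorisation.
Let $\Psi=\bigoplus_m \Psi_m$, where $\Psi_m$ is the multiplicity space in $K_m$ of the constant sheaf on the diagonal, placed in degree $2$.
Then the analogues of $A$, $\hcal_\lambda$ and $\Gamma_S$ formed from $K$ are obtained from those of $SL_2$ by extending scalars to $R$
and tensoring with $\sym \Psi$, $\sym \Psi$ and $(\sym \Psi)^{\otimes S}$ respectively.
This respects products and the maps (\ref{eq:generic}).
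\end{lemma}
\begin{proof}
Each $K_k$ is canonically a sum of intersection complexes of local systems on the strata.
Consider the stratum with a bundle of charge $j$ and $n_m$ ideal points of multiplicity $m$.
On a dense open subset, the bundle and the various ideal points have disjoint spectra.
There factorisation identifies the local system with $\bigotimes_m \Psi_m^{\otimes n_m}$, the monodromy being by permutations.
So the corresponding summand is the direct image of
\[
\ic(U_j(SL_2)) \boxtimes \mathop{\boxtimes}_m \sym^{n_m}\big(\Psi_m \otimes \cc_{\cc^2}[2]\big)
\]
under the finite map from $U_j(SL_2) \times \prod_m \SP^{n_m}\cc^2$.
These identifications commute with factorisation, since that can be checked on dense open subsets of the strata.
Now take cohomology, with or without hyperbolic restriction. Each disc of $D_S$ contributes one copy of $\sym\Psi$.
\end{proof}

\subsection{The comparison for $SL_2$}

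\begin{proposition}\label{prop:rankone}
For $G=SL_2$ there is a $W$-equivariant isomorphism of bigraded $R$-algebras $A[\delta^{-1}] \cong F$.
It carries $A$ to $\ocal$, each of the two modules $\hcal_\lambda$ to $\hcal$, and $\Gamma_S$ to $\Lambda_S$.
\end{proposition}
\begin{proof}
Let $T$ act on $V=\cc^2$ with weights $\pm\alpha$ and put $P(u)=u^2-\alpha^2$.
We use the Gieseker resolution $\mcal_k \to U_k$, see \cite{Nak99}.
It parametrises a $k$-dimensional space $K$ with endomorphisms $B_1,B_2$ and maps $I \colon V \to K$, $J \colon K \to V$,
such that $[B_1,B_2]+IJ=0$ and $I(V)$ generates $K$. Let $\kcal$ be the tautological bundle, with Chern roots $x_i$.
Factorisation lifts to $\mcal_k$ by splitting $K$ into generalised eigenspaces, and $\kcal$ becomes a direct sum.

The resolution is semismall, and its fibre over $m \cdot 0$ is irreducible of dimension $2m-1$ \cite{Bara00}.
So Lemma \ref{lem:split} applies to the direct image of $\cc[4k]$, with $\Psi_m$ spanned by one $W$-invariant class $\eta_m$.
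We use a tilde for the objects formed from $\mcal_k$. Those for $U_k$ are recovered by setting all copies of the $\eta_m$ to zero.

\emph{Step 1: the modules $\hcal_\lambda$.}
The $T$-fixed components of $\mcal_k$ are products $\hilb^{k_+} \times \hilb^{k_-}$ of Hilbert schemes of $\cc^2$, on which $\kcal$ has weights $\pm\alpha$.
The module $\tilde\hcal_\lambda$ is dual to the equivariant Borel--Moore homology of the attracting set.
That homology is freely spanned by the stable envelopes of Maulik and Okounkov.
The stable envelope of a class on a fixed component restricts there to its product with the Euler class of the repelling normal bundle, up to sign.
Its other restrictions are divisible by the weight of the symplectic form \cite[Section 3.7]{MO19}, which is zero here.
So $\tilde\hcal_\lambda$ is spanned by the direct images of compactly supported classes on the fixed components, each divided by this Euler class.

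The homology of $\coprod_m \hilb^m$ is polynomial on the classes of the punctual Hilbert schemes $Z_m$ \cite{Nak99}.
So $\tilde\hcal_\lambda$ is polynomial over $R$ on classes $u_{+,m}$ and $u_{-,m}$ of degree $2$.
They come from $Z_m$ in the first and second factors, where the Euler class is $\prod_i(x_i \pm \alpha)$ up to sign.
In particular $\tilde\hcal_\lambda$ does not depend on $\lambda$.

Let $g(u)$ stand for a pair of generic invertible power series at $u=\pm\alpha$.
Then $\chi(\gamma)=\int \gamma \prod_i g(x_i)$ defines a ring homomorphism on $\tilde A[\alpha^{-1}]$.
On $Z_m$, the non-equivariant integral of $\prod_i g(x_i)$ is a non-zero constant times the coefficient of $u^{m-1}$ in $g^m$, see \cite{BN07}.
(Under the identification of \cite{Vas01}, $Z_m$ is a power sum. Expanding it in hook Schur functions turns the integral into
the limit of an $(m-1)$-fold difference quotient of $g^m$.) So we may normalise our classes by
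\[
\chi(u_{\pm,m})=\frac1m \res_{u=\pm\alpha}\,(g/P)^m .
\]
By Lagrange inversion, $\chi$ takes the series $u_\pm(z)=\pm\alpha+\sum_m u_{\pm,m}z^m$ to the two solutions of $P(u)=zg(u)$.
Their coefficients of positive charge are algebraically independent, so $\chi$ is injective.
The Weyl group exchanges $u_+$ and $u_-$. We put $\varphi=(u_+-u_-)/2$.

\emph{Step 2: the ring $A$.}
The class $\eta_m$ lies in $\tilde\hcal_\lambda$, is invariant and has degree $2$. So it is a multiple of $u_{+,m}+u_{-,m}$.
Under $\chi$, multiplication by $c_1(\kcal)$ becomes the derivation $g \mapsto ug$.
By Lagrange inversion it sends $u_{+,m}+u_{-,m}$ to $m/2$ times the coefficient of $z^m$ in $u_+^2+u_-^2$.
Thus $\tilde A$ contains the $\eta_m$ and the coefficients of $\varphi^2$.
Setting the $\eta_m$ to zero gives $\hcal_\lambda=\hcal$ and $A \supset \ocal$.
The Poincar\'e series of $A$ and $\ocal$ agree, so $A=\ocal$.
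By Proposition \ref{prop:free}, $\Gamma_S$ is now a free submodule of $F^{\otimes S}$.

\emph{Step 3: Hecke operators.}
Let $\pcal$ be the variety of points of $\mcal_k$ together with an invariant line $L \subset \ker J$.
Forgetting $L$ gives a proper map $\rho \colon \pcal \to \mcal_k$, and dividing by $L$ gives $\rho' \colon \pcal \to \mcal_{k-1}$.
For fixed $L$, the ADHM equation takes values in $\Hom(K/L,K)$.
A map $K \to K/L$ that annihilates the image of its derivative intertwines $B_1$ and $B_2$ and kills $I(V)$, so it is zero.
Hence $\pcal$ is smooth of dimension $4k-1$.

Let $\mathcal B$ be the kernel of the second map in the monad
$\kcal(-1) \to \kcal^2 \oplus V \to \kcal(1)$ on $\mcal_k \times \pp^2$. It is a bundle of rank $k+2$.
The first map gives a section of $\Hom(L,\mathcal B)(1)$ on $\pp(\kcal) \times \pp^2$ with zero scheme $\pcal$.
This section is transverse, by the dimension count. Let $\xi=c_1(L)$ and let $v$ be the hyperplane class.
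For a polynomial $f$, the projective bundle formula shows that $-\rho_*f(\xi)$ is the coefficient of $u^{-1}v^2$ in the expansion at $u=\infty$ of
\[
f(u)P(u-v)\prod_i \frac{(x_i-u+v)^2}{(x_i-u)(x_i-u+2v)}.
\]
Modulo $v^3$ the product is $1+v^2\sum_i (u-x_i)^{-2}$. Hence $-\rho_* f(\xi)=\sum_i (fP)'(x_i)$.

Define $E_a\gamma=-\rho'_!(\xi^a\rho^*\gamma)$ for $a \geqslant 0$.
Since $\rho'^*\kcal=\rho^*\kcal/L$, the last formula with $f=u^a/g$ shows that $E_a$ acts as the derivation $\log g \mapsto (u^aP/g)'$.
Differentiating the identity $(P/g)(u_\pm)=z$, we find that $E_a u_\pm=\theta(zu_\pm^a)$.
Let $E_{m,a}$ be the derivation $u_\pm \mapsto \theta(z^m u_\pm^a)$. Then $[E_{1,0},E_{m,a}]=aE_{m+1,a-1}$.
So the $E_a$ generate all the $E_{m,a}$ as a Lie algebra.

\emph{Step 4: the modules $\Gamma_S$.}
Over $U_k(D_S)$, the variety $\pcal$ is a disjoint union of open pieces indexed by the disc that contains the eigenvalue of $B_2$ on $L$.
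The map $\rho'$ sends each piece into the preimage of $U_{k-1}(D_S)$.
So each $s \in S$ gives an operator on $\tilde\Gamma_S$, by the formula for $E_a$.
By factorisation, it acts on $\tilde A^{\otimes S}$ as $E_a$ in the factor $s$.
Hence $\tilde\Gamma_S$ is stable under $E_{m,1}$ in each factor.
This derivation preserves the ideal generated by the $\eta_j$ and sends $\varphi$ to $\theta(z^m\varphi)$.
So $\Gamma_S$ is stable under the $e_{\kappa,s}$. As $\mu(\Gamma_S) \subset A=\ocal$, we have $\Gamma_S \subset \Lambda_S$.
The two have the same Poincar\'e series by Proposition \ref{prop:free} and Lemma \ref{lem:taylor}, so they are equal.
\end{proof}

\section{The general group}\label{sec:general}

\subsection{Restriction to a wall}
The perversity statement in the next proof is the hyperbolic semismallness of \cite{BFN16}.
We give an argument that covers all types.

\begin{proposition}\label{prop:wall}
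The module $\hcal'=\hcal_\lambda$ does not depend on the regular cocharacter $\lambda$, and it is a $W$-stable subring of $A[\delta^{-1}]$.
For each root $\beta$ there are a series $\varphi'_\beta(z)$ in $z^{\iota(\beta)}$, with constant term $\beta/2$, and a
space $\Psi'_\beta$ with the following properties.
\begin{enumerate}
\item The ring $\hcal'$ is polynomial over $R$ on $\Psi'_\beta$ and the other coefficients of $\varphi'_\beta$. These all have degree $2$,
and the coefficient of $z^m$ has charge $m$.
\item The reflection $s_\beta$ fixes $\Psi'_\beta$ and changes the sign of $\varphi'_\beta$.
\item The ring $A_{(\beta)}$ is generated over $R_{(\beta)}$ by $\Psi'_\beta$ and the coefficients of $(\varphi'_\beta)^2$.
The module $(\Gamma_S)_{(\beta)}$ is the ring generated over $R_{(\beta)}$ by $\Lambda^1_S(\varphi'_\beta)$ and the copies of $\Psi'_\beta$.
\end{enumerate}
\end{proposition}
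\begin{proof}
Let $\nu$ be a cocharacter on the wall of $\beta$ and on no other wall. Put $K_k=\Phi_\nu\ic(U_k)$, a semisimple complex on $Y_k$.
These complexes inherit factorisation isomorphisms. We have $K_{\iota j}=\cc[4j]$ on $M_j(SL_2)$,
because the attracting and repelling normal bundles are dual under the symplectic form.
After inverting the equivariant parameter of $\nu$, the cohomology sheaves of $K_k$ agree with those of the restriction of $\ic$.
So $K_k$ is smooth along the strata.

We show by induction on $k$ that $K_k$ is perverse for every such $\nu$.
By factorisation and the inductive hypothesis, $K_k$ is the sum of a perverse sheaf, of the form described in Lemma \ref{lem:split},
and a complex $N$ made of non-trivial shifts of $\cc[2]$ on the diagonal.
The modules $\hcal_\lambda$ for the two chambers next to $\nu$ are found by applying the two hyperbolic restrictions of $SL_2$ to $K_k$.
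Both leave $N$ unchanged. They give the same module on the other summands, by Proposition \ref{prop:rankone}.
Any two chambers are joined by a gallery, so in charge $k$ the module $\hcal_\lambda$ does not depend on $\lambda$.

An element of this module of degree less than $2$ comes from $N$. By (\ref{eq:loc}) it lies in $A_{(\beta)}$.
This holds for every $\beta$, and $A$ is free, so the element lies in $A$.
It is therefore zero, as $A$ has nothing of positive charge below degree $4$.
So $N$ contributes nothing below degree $2$. The same argument for $-\nu$, with Verdier duality, shows that
$N$ has no generators above degree $2$. Thus $N=0$.

Now Lemma \ref{lem:split} applies to $K$. Together with (\ref{eq:loc}) and Proposition \ref{prop:rankone} it gives (1) and (3).
Statement (2) follows because $K$ is equivariant for the centraliser of $\nu$, which is connected and has Weyl group $\{1,s_\beta\}$.
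Finally, $W$ permutes the $\hcal_\lambda$, so it preserves $\hcal'$.
\end{proof}

\subsection{The comparison theorem}

\begin{theorem}\label{thm:compare}
For every $G$ there is a $W$-equivariant isomorphism of bigraded $R$-algebras $A[\delta^{-1}] \cong F$
that carries $A$ to $\ocal$ and $\Gamma_S$ to $\Lambda_S$ for all non-empty $S$.
\end{theorem}
\begin{proof}
Let $V_m$ be the part of $\hcal'$ of charge $m$ and degree $2$, and let $V=\bigoplus_{m \geqslant 0} V_m$.
Then $V_0=\ttt^*$ and $\hcal'=\sym V$. Comparing ranks with Theorem \ref{thm:bfg}(3) gives $\dim V_m=\dim \hh_m$.
A $W$-invariant element of $V_m$ with $m>0$ lies in every $A_{(\beta)}$, hence in $A$, so it is zero. Thus $V^W=0$.

We claim that $V_m \cong \hh_m^*$ as representations of $W$. Suppose first that $m \not\equiv 0$.
Then the short reflections act trivially on $V_m$ and the long ones act as reflections.
The dimension of $V_m$ is the number of long simple roots and there are no invariants.
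So the $(-1)$-eigenlines of the long simple reflections are independent.
The braid relations now force $V_m$ to be the reflection representation of the symmetric group that they generate.

Suppose next that $m>0$ and $m \equiv 0$. The quadratic invariant has $\epsilon_i=0$, so by Theorem \ref{thm:bfg}(3) there is a non-zero
$Q \in A^W$ of charge $m$ and degree $4$. It is an element of $\sym^2V$.
For a root $\beta$, write $Q=Q_\beta^++Q_\beta^-$, where $Q_\beta^\pm$ lies in the symmetric square of the $(\pm1)$-eigenspace of $s_\beta$.
Both $Q$ and $Q_\beta^+$ lie in $A_{(\beta)}$, and so $Q_\beta^-$ does too.
Reduce modulo the cube of the ideal generated by all the coefficients of $\varphi'_\beta$.
By Proposition \ref{prop:wall}(3), we find a constant $c_\beta$ with
\begin{equation}\label{eq:quad}
Q_\beta^-=c_\beta \cdot \big(\text{the coefficient of } z^m \text{ in } (\varphi'_\beta)^2\big).
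\end{equation}
If every $c_\beta$ were zero, $Q$ would lie in $\sym^2(V^W)=0$. So $Q$ has a non-zero component in $V_0 \otimes V_m$.
Since $V_0$ is irreducible and has the same dimension as $V_m$, this component is a perfect pairing.
That proves the claim, and it also shows that every $c_\beta$ is non-zero.

We thus have a $W$-equivariant isomorphism of $R$-algebras $\hcal' \cong \hcal$, which we may rescale on each $V_m$ with $m>0$.
Fix a long root $\beta$. The coefficients of $z^m$ in $\varphi'_\beta$ and in $\varphi_\beta$ span the same eigenline of $s_\beta$.
So we may arrange that $\varphi'_\beta$ is a constant multiple of $\varphi_\beta$.

It remains to treat a short root $\gamma$, if there is one. For the same reason as before,
\[
\varphi'_\gamma(z)=\sum_{j \geqslant 0} n_j\,\tilde\gamma(\varphi_{rj})\,z^{rj}
\]
for some non-zero constants $n_j$. By Schur's lemma, the class $Q$ above is a linear combination of the functions
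$\langle\varphi_i,\varphi_j\rangle$ with $i+j=m$.
The minus part of $\langle\varphi_i,\varphi_j\rangle$ at $\beta$ is $\tilde\beta(\varphi_i)\tilde\beta(\varphi_j)$ times a constant independent of $i$ and $j$,
and similarly at $\gamma$. So equation (\ref{eq:quad}) for $\beta$ shows that $Q$ is a multiple of the coefficient of $z^m$ in
$\langle\varphi,\varphi\rangle$. Equation (\ref{eq:quad}) for $\gamma$ then gives $n_in_j=n_0n_{i+j}$ whenever $r(i+j)=m$.
This holds for all $m$, so $\varphi'_\gamma(z)=n_0\varphi_\gamma(cz)$ for some $c$.

By (\ref{eq:rescale}), Lemma \ref{lem:local} and Proposition \ref{prop:wall}(3), the modules $\Gamma_S$ and $\Lambda_S$ have the same
localisation at one root of each length, as do $A$ and $\ocal$. By equivariance this holds at every root.
They also agree after inverting $\delta$. A free $R$-module is the intersection of its localisations at the primes of height one.
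Hence $A=\ocal$, which is a polynomial algebra. Proposition \ref{prop:free} now shows that $\Gamma_S$ is free,
and $\Lambda_S$ is free by Lemma \ref{lem:taylor}. So the same argument gives $\Gamma_S=\Lambda_S$.
\end{proof}

This supplies the last ingredient of Theorem \ref{thm:main}.
The rational homology of every instanton moduli space on $S^4$ is therefore determined by the invariant
polynomials of the root system $X$ and the automorphism $\tau$.

\end{document}
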